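\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{parskip}

\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\h}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ph}{{\varphi}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\av}{\frac{1}{|S|}\sum_{b\in S}}
\newcommand{\as}[1]{\langle #1\rangle}

\begin{document}
\title[AC spectrum for percolation on hyperbolic groups]{Absolutely continuous spectrum for quantum percolation on hyperbolic groups}
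\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Bernoulli bond or site percolation on an arbitrary Cayley graph of a non-elementary hyperbolic group, or on a regular tessellation of the hyperbolic plane. We show that, for all parameters $p$ close to one, the adjacency operator of every infinite cluster almost surely has absolutely continuous spectrum. Moreover, this part of the spectrum reaches the upper spectral edge. In particular, the quantum percolation threshold of all these graphs is smaller than one.
\end{abstract}

\maketitle

\section{Introduction and main result}

Quantum percolation asks whether extended states survive when a small fraction of the edges or vertices of a graph is removed at random. For trees the answer is known. Building on the methods developed for random potentials \cite{Kl,ASW,FHS}, Keller \cite{Ke} found absolutely continuous spectrum for Galton Watson trees without leaves that are close to a tree of finite cone type. Bordenave \cite{Bo} treated Bernoulli percolation on regular trees, and Arras and Bordenave \cite{AB} gave a quantitative criterion. In the opposite direction, Becker and Oltman \cite{BO2} showed that there is no absolutely continuous spectrum slightly above the classical threshold. For the averaged spectral measure, which is a different question, see \cite{BSV,BCS}.

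All of these proofs of extended states start from the recursion for the Green function, and hence from the fact that removing a vertex splits a tree into independent pieces. Here we prove the existence of an extended phase on every Cayley graph of every non-elementary hyperbolic group. In general such a graph has only one end, and its Green function satisfies no recursion of this kind.

Beyond trees there has been recent progress for random potentials. Becker and Oltman \cite{BO1} obtain absolutely continuous spectrum for the Anderson model on the hyperbolic square lattice; see \cite{CMB} for the physics of disordered hyperbolic lattices. The preprint \cite{O} does so for weak uniformly distributed potentials on $\Z^d$, $d\geq3$. Bernoulli disorder on $\Z^d$ in sufficiently high dimension is the subject of the preprint \cite{LSZ}, compare the account in \cite{YY}. We are not aware of an earlier result for percolation on general hyperbolic groups.

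The work closest in spirit to ours is that of Aizenman and Warzel \cite{AW}. They discovered that, on trees, resonances between distant sites produce absolutely continuous spectrum even in the Lifshitz tail. Our extended states come from the same mechanism. However, in \cite{AW} the resonances are obtained by varying a potential which has a density, and their effect is followed through the tree recursion. Neither tool is available here, and the main task is to replace both.

\subsection{The model}

Let $X$ be a connected, locally finite simple graph, which we identify with its vertex set. We impose the following assumption:
\begin{itemize}
\item[(H)] A non-elementary hyperbolic group $\Gamma$ acts on $X$ by automorphisms, transitively on the vertices and with finite stabilizers.
\end{itemize}
Then $X$ is Gromov hyperbolic. We denote the vertex degree by $K$, the graph distance by $d$ and the closed balls by $B(x,n)$. We fix a vertex $o$ and let $B_n=B(o,n)$. Let $A$ be the adjacency operator on $\ell^2(X)$ and
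\[
\rho=\|A\|=\max\sigma(A).
\]

Let $p\in(0,1)$. In \emph{bond percolation} each edge is open with probability $p$, independently of the others. In \emph{site percolation} each vertex is, and an edge is open if both of its endpoints are. We treat both models at once and denote the probability space by $(\Omega,\PP)$. We study the operator $H=H(\omega)$ on $\ell^2(X)$ given by
\[
Hf(x)=\sum_{y:\ \{x,y\}\text{ is an open edge}}f(y).
\]
It is the direct sum of the adjacency operators $A(\cC)$ of the clusters $\cC$, that is, of the connected components formed by the open edges. Since $0\le H(x,y)\le A(x,y)$, we have $\|H\|\le\rho$.

\subsection{Main result}

We write $\sigma_{\mathrm{ac}}$ for the absolutely continuous spectrum.

\begin{Thm}
Let $X$ satisfy \emph{(H)}. There is $p_0<1$ such that for bond or site percolation with any $p\in(p_0,1)$, almost surely every infinite cluster $\cC$ satisfies
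\[
\rho\in\sigma_{\mathrm{ac}}(A(\cC)).
\]
That is, $A(\cC)$ has absolutely continuous spectrum in $(E_0,\rho)$ for every $E_0<\rho$.
\end{Thm}

We also obtain a statement for the Laplacian $\Delta(\cC)f(x)=\sum_{y}(f(x)-f(y))$, where $y$ runs over the neighbors of $x$ in $\cC$. This is the operator considered in \cite{Ke}.

\begin{Cor}
Assume in addition that $X$ is bipartite and that $\Gamma$ is transitive on the edges. Then, for bond percolation with $p$ close to one, almost surely every infinite cluster satisfies $\|\Delta(X)\|\in\sigma_{\mathrm{ac}}(\Delta(\cC))$.
\end{Cor}

\begin{Remark}
(a) Assumption (H) holds for the Cayley graph of a non-elementary hyperbolic group with respect to any finite generating set. This includes surface groups, cocompact lattices in all rank one simple Lie groups, and hyperbolic groups with property (T). It also holds for every regular tessellation of the hyperbolic plane by compact polygons. The corollary applies to such a tessellation if the polygons have an even number of sides.

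(b) We assume neither planarity nor a large degree, and we use no information about the spectral type of $A$.

(c) On $\Z^d$ one expects localization at the spectral edge. The theorem shows that on hyperbolic graphs no interval at the upper edge is localized when $p$ is close to one. This is the analogue for percolation of the absence of a mobility edge found in \cite{AW}. Whether the phenomena of \cite{AW} occur for random geometry was asked in \cite[Remark~(d)]{Ke}.

(d) We prove existence only. We do not show that the absolutely continuous spectrum fills an interval, and we do not exclude singular spectrum. Indeed, percolation operators have eigenfunctions of finite support, see \cite{V}. The number $p_0$ is not explicit, and general non-amenable graphs are not covered.
\end{Remark}

\subsection{Outline of the proof}

We assume that the spectrum near $\rho$ is singular and derive two incompatible bounds on the kernel of $e^{tH}$, averaged over a large finite set $S$ of endpoints.

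The replacement for the tree recursion is the following observation. If we remove a vertex $b$, then a wave coming from $a$ is scattered into the directions in which $b$ radiates. Hyperbolicity limits the number of vertices $b$ which can receive a substantial share of this wave. We combine this with the same statement for $a$ and $b$ interchanged. The unknown normalizations of the two waves then cancel, and we obtain an upper bound on the probability that the Green function $G(a,b)$ is large, see Lemma~\ref{l:two}.

The replacement for a density of the disorder is the energy variable. The Borel transform of a singular measure has heavy tails, whatever the measure, see Lemma~\ref{l:tails}. Comparing the two bounds leads to Proposition~\ref{p:key}. Roughly speaking, it states that for singular spectrum and a random set $D$,
\[
\av\EE\big(1_{\{o\in D\}}|\ph(H)(o,b)|\big)\ \lesssim\ |S|^{-1/2}\,\PP(o\in D)^{1/4}\,\EE\,\ph(H)(o,o),
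\]
up to an error which decays faster in $|S|$. The factor $|S|^{-1/2}$ is the borderline decay for $\ell^2$. The point is the additional factor $\PP(o\in D)^{1/4}$.

Near $\rho$ the density of states comes from rare regions, so that we can choose $D$ very sparse at almost no cost, see Lemma~\ref{l:rare}. On the other hand, for $p$ close to one the kernel decays away from these regions at nearly the borderline rate, see Lemma~\ref{l:slow}. This is the contradiction.

In Section~\ref{s:prel} we collect the facts about Green functions and hyperbolic groups that we need. Section~\ref{s:ineq} contains the estimates just described, and they are combined in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:prel}

The letters $c,C$ denote positive constants which may change from line to line. They depend only on $X$, on $\Gamma$ and, in statements about percolation, on $p$. When an integer $n\geq1$ has been fixed, we write $a\lesssim b$ for $a\le Cn^Cb$. The upper half plane is denoted by $\h$, and $T(x,y)=\as{\delta_x,T\delta_y}$ is the kernel of an operator $T$.

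\subsection{Basic facts about the Green function}

For a finite real measure $\nu$ of compact support, let $F_\nu(z)=\int(t-z)^{-1}d\nu(t)$, $z\in\h$. The boundary values $F_\nu(E)=F_\nu(E+i0)$ exist for almost every $E\in\R$. They are almost everywhere non-zero if $\nu\neq0$, and almost everywhere real if $\nu$ is singular. For positive singular $\nu$, Boole's identity states that
\begin{equation}\label{e:boole}
\Leb\{E : |F_\nu(E)|>u\}=2\nu(\R)/u,\qquad u>0,
\end{equation}
see \cite[Chapter~7]{CMR}. Hence, for real singular $\nu$ the left hand side is at most $4|\nu|(\R)/u$. We also need a lower bound for signed measures, which is classical in nature.

\begin{lemma}\label{l:tails}
Let $\nu$ be a finite real singular measure of compact support and $\theta>0$. Then
\[
|\nu(\R)|\le\frac{\theta}{\pi}\int_0^\infty\frac{u}{u^2+\theta^2}\,\Leb\{E : |F_\nu(E)|>u\}\,du .
\]
\end{lemma}
\begin{proof}
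We may assume $\nu(\R)\geq0$. The function $F_\nu$ is a difference of two analytic functions with non-negative imaginary part. So $w=1-iF_\nu/\theta$, transferred to the disc, lies in the Hardy space $H^{1/2}$, and $\log|w|$ is bounded by the Poisson integral of its boundary values, see \cite{D}. As $F_\nu(E)$ is real,
\[
\log|w(iy)|\le\frac{1}{2\pi y}\int_\R\log\big(1+F_\nu(E)^2/\theta^2\big)\,dE,\qquad y>0 .
\]
We have $w(iy)=1+\nu(\R)/(\theta y)+O(y^{-2})$. We multiply by $\theta y$, let $y\to\infty$ and insert $\log(1+F^2/\theta^2)=\int_0^{|F|}2u(u^2+\theta^2)^{-1}du$.
\end{proof}

Let $G=(H-z)^{-1}$, $z\in\h$. The Green function $G(x,y)=G(y,x)$ is the Borel transform of a real measure $\mu_{x,y}$ of total variation at most one, and $G(x,x)\ne0$.

For $b\in X$, let $\omega^b$ be the configuration obtained from $\omega$ by closing $b$ in site percolation, or by closing all edges at $b$ in bond percolation. For any function $f$ on $\Omega$ we write $f^b(\omega)=f(\omega^b)$. Then $f^b$ is independent of the at most $K$ variables which were set to zero, and it equals $f$ when these vanish. Therefore,
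\begin{equation}\label{e:flip}\tag{$\spadesuit$}
\EE(f^b)\le(1-p)^{-K}\,\EE(f),\qquad f\geq0 .
\end{equation}
Moreover, for $a\neq b$,
\begin{equation}\label{e:rank}\tag{$\clubsuit$}
G^b\delta_a=G\delta_a-\frac{G(a,b)}{G(b,b)}\,G\delta_b ,
\end{equation}
because the right hand side vanishes at $b$ and solves $(H-z)f=\delta_a$ away from $b$.

\subsection{Invariance and rapid decay}

All stabilizers have the same finite order. This gives the \emph{mass transport principle}: $\sum_yf(o,y)=\sum_xf(x,o)$ for every $\Gamma$-invariant $f:X\times X\to[0,\infty)$, see \cite[Chapter~8]{LP}. As a consequence,
\[
\tau(T)=\EE\,T(o,o)
\]
is a trace on the uniformly bounded $\Gamma$-equivariant random operators. By a \emph{random set} we always mean a measurable $\Gamma$-equivariant map $\omega\mapsto U(\omega)\subseteq X$.

Let $\Gamma_n=\{g\in\Gamma : go\in B_n\}$. Hyperbolic groups have the \emph{rapid decay property} \cite{J,dH}: convolution with a function $f$ supported in $\Gamma_n$ has norm at most $Cn^C\|f\|_2$ on $\ell^2(\Gamma)$. We use this in two forms. First, we identify $\ell^2(X)$ with a subspace of $\ell^2(\Gamma)$. Then every $\Gamma$-invariant kernel $Q$ on $X$ which vanishes for $d(x,y)>n$ satisfies
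\begin{equation}\label{e:RD1}
\|Q\|\lesssim\|Q\delta_o\| .
\end{equation}
Secondly, by duality, vectors $f_1,f_2$ in a subrepresentation of a multiple of the regular representation satisfy
\begin{equation}\label{e:RD2}
\sum_{g\in\Gamma_n}|\as{f_1,gf_2}|^2\lesssim\|f_1\|^2\|f_2\|^2 .
\end{equation}
This applies to $\ell^2(X)$. It also applies to the functions of mean zero in $L^2(\Omega,\PP)$, and thus to covariances. Indeed, the non-empty finite products of centered and normalized coordinates form an orthonormal basis of this space, and $\Gamma$ permutes this basis with finite stabilizers.

\subsection{Hyperbolic geometry}

For background see \cite{GH}. For a constant $R\in\N$, let
\[
I(x,y)=\{v\in X : d(x,v)+d(v,y)\le d(x,y)+R\}.
\]
Since triangles are thin, we can fix $R$ such that, for all $a,b,x\in X$ and $n\geq1$,
\begin{equation}\label{e:center}
I(a,b)\cap I(a,x)\cap I(b,x)\neq\emptyset,\qquad |I(a,x)\cap B(a,n)|\le Cn .
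\end{equation}
The second bound holds because $I(a,x)$ stays within bounded distance of a geodesic. Such centers are familiar from proofs of rapid decay, see \cite{S}. The next lemma uses the covering from \cite{R}.

\begin{lemma}\label{l:partition}
For every $r\in\N$ there are functions $\chi_i:X\to[0,1]$ with supports of diameter at most $8r$ such that $\sum_i\chi_i^2=1$ and $\sum_i(\chi_i(x)-\chi_i(y))^2\le Cr^{-2}$ for all neighbors $x,y$.
\end{lemma}
\begin{proof}
For $x\in X$ let $j(x)=\lfloor d(o,x)/r\rfloor$. If $j(x)\geq3$, choose $x^*$ on a geodesic from $o$ to $x$ with $d(o,x^*)=(j(x)-2)r$. Otherwise let $x^*=o$. The fibers $Y_i$ of the map $x\mapsto x^*$ have diameter at most $6r$. If $j(x)=j(y)\geq3$ and $d(x,y)\le4r$, then the Gromov product of $x$ and $y$ at $o$ is at least $(j(x)-2)r$, so $d(x^*,y^*)\le C$. Hence, a ball of radius $2r$ meets at most $C$ fibers.

The vector with entries $(1-d(x,Y_i)/r)_+$ has Euclidean norm at least one, and it changes by at most $C/r$ when $x$ moves to a neighbor. We let $(\chi_i(x))_i$ be its normalization.
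\end{proof}

\subsection{The unperturbed heat kernel}

Let
\[
h_t(E)=e^{t(E-\rho)},\qquad g_t=h_t(A),\qquad \cG(x,y)=\int_0^\infty g_t(x,y)\,dt=\sum_{j\geq0}\rho^{-j-1}A^j(x,y).
\]
We use two theorems of Gou\"ezel \cite[Theorems~1.1 and~2.3]{G} on symmetric random walks on $\Gamma$ whose support is finite and generates the group. We apply them to the uniform measure on $\{g: d(o,go)=1\}$, whose $j$-th convolution power at $g$ is a fixed multiple of $K^{-j}A^j(o,go)$, $j\geq1$. They state that
\begin{itemize}
\item $\rho^{-j}j^{3/2}A^j(o,o)$ converges to a positive limit, along even $j$ if $X$ is bipartite;
\item $\cG(x,y)\le C\,\cG(x,v)\,\cG(v,y)$ whenever $v$ lies on a geodesic from $x$ to $y$.
\end{itemize}
It follows that, for $t\geq1$,
\begin{equation}\label{e:heat}
ct^{-3/2}\le g_t(o,o)\le Ct^{-3/2},\qquad g_t(x,y)\le Ce^{-c\,d(x,y)} .
\end{equation}
Indeed, the first bound follows by averaging $j$ over a Poisson distribution of mean $\rho t$. In particular $\cG(o,o)<\infty$. As $g_t(o,x)\le g_t(o,o)$, dominated convergence gives $\cG(o,x)\to0$ for $x\to\infty$. Then $\cG$ decays exponentially by the second item. Finally, $g_t(x,y)\le e^\rho\cG(x,y)$, since $g_{t+s}(x,y)\geq e^{-\rho}g_t(x,y)$ for $s\in[0,1]$.

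The next lemma says that the heat kernel comes close to the slowest decay which $\|g_t\|\le1$ allows.

\begin{lemma}\label{l:slow}
For every $\eps>0$ there are $t_0,\lambda>0$ and $n_0\in\N$ such that for all $k\in\N$
\[
\big|\{b\in B_{kn_0} : g_{kt_0}(o,b)\geq e^{-k\lambda}\}\big|\geq e^{2(1-\eps)k\lambda}.
\]
\end{lemma}
\begin{proof}
Let $t$ be large. By \eqref{e:heat}, and by \eqref{e:RD2} with $f_1=f_2=g_{t/2}\delta_o$,
\[
\sum_{x\in X}g_t(o,x)^2=g_{2t}(o,o)\geq ct^{-3/2},\qquad \sum_{x\in B_n}g_t(o,x)^2\le Cn^Ct^{-3}.
\]
So, for a small constant $\alpha>0$, the vertices with $d(o,x)>t^\alpha$ contribute at least $ct^{-3/2}$ to the first sum. They satisfy $0<g_t(o,x)\le e^{-ct^\alpha}$ by \eqref{e:heat}. Hence, there is an integer $\lambda\geq ct^\alpha$ such that the vertices with $e^{-\lambda}\le g_t(o,x)<e^{1-\lambda}$ contribute at least $ct^{-3/2}\lambda^{-2}$. The number $M$ of vertices with $g_t(o,x)\geq e^{-\lambda}$ is therefore at least $c\lambda^{-C}e^{2\lambda}$.

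Let $Q(x,y)=1$ if $g_t(x,y)\geq e^{-\lambda}$ and $Q(x,y)=0$ otherwise. By \eqref{e:heat}, $Q$ vanishes beyond a distance $n_0\le C\lambda$, and $\|Q\|^2\le C\lambda^CM$ by \eqref{e:RD1}. The function $Q^k\delta_o$ has $\ell^1$-norm $M^k$. By the Cauchy--Schwarz inequality, its support has at least
\[
M^{2k}/\|Q\|^{2k}\geq(c\lambda^{-C}e^{2\lambda})^k
\]
elements. This support lies in $B_{kn_0}$, and on it $g_{kt}(o,\cdot)\geq e^{-k\lambda}$ by the semigroup property. Since $\lambda\to\infty$ as $t\to\infty$, it suffices to take $t_0=t$ large.
\end{proof}

\section{The fundamental inequalities}\label{s:ineq}

In this section $p\in(0,1)$ is arbitrary. In the first three subsections we fix $n\geq1$ and a non-empty set $S\subseteq B_n\setminus\{o\}$, and we put
\[
\xi=|S|^{-1/2}.
\]

\subsection{The substitute for the recursion}

Let $z\in\h$. For $a\in X$ and $v\in B(a,n+R)$, the share of the wave $G\delta_a$ which lies behind $v$ is
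\[
m_a(v)=\frac{1}{\|G\delta_a\|^2}\sum_{x:\ v\in I(a,x)}|G(a,x)|^2 .
\]
For all other $v$ let $m_a(v)=0$. By \eqref{e:center},
\begin{equation}\label{e:sum}
\sum_{v\in X}m_a(v)\le Cn .
\end{equation}
For $a\ne b$ we define
\[
\vartheta_{a,b}=\frac{|G(a,b)|}{|G(b,b)|}\,\frac{\|G\delta_b\|}{\|G\delta_a\|},\qquad
\kappa_{a,b}=\vartheta_{a,b}\vartheta_{b,a}=\frac{|G(a,b)|^2}{|G(a,a)G(b,b)|}.
\]
We have no control over the norms $\|G\delta_a\|$ as $z$ approaches the real axis. It is essential that they cancel in $\kappa_{a,b}$.

\begin{lemma}[Scattering estimate]\label{l:scatter}
Let $\eps_n=c/n$ with $c$ small enough. For all $\omega\in\Omega$, $z\in\h$ and $a\neq b$ with $d(a,b)\le n$, there is $w\in I(a,b)$ such that
\[
m_b(w)\geq\eps_n\qquad\text{and}\qquad m_a(w)+m_a^b(w)\geq\eps_n\min\{1,\vartheta_{a,b}^2\}.
\]
\end{lemma}
\begin{proof}
The set $I(a,b)$ is contained in $B(a,n+R)\cap B(b,n+R)$. By \eqref{e:center}, the at most $Cn$ sets
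\[
Y_w=\{x : w\in I(a,x)\cap I(b,x)\},\qquad w\in I(a,b),
\]
cover $X$. Choose $w$ with $\|1_{Y_w}G\delta_b\|^2\geq\|G\delta_b\|^2/(Cn)$. This gives the first bound.

Let $\vartheta=\vartheta_{a,b}$. By \eqref{e:rank} we have $\|G^b\delta_a\|\le(1+\vartheta)\|G\delta_a\|$. Restricting \eqref{e:rank} to $Y_w$, we obtain
\[
\frac{\vartheta}{\sqrt{Cn}}\le\frac{\|1_{Y_w}G\delta_a\|+\|1_{Y_w}G^b\delta_a\|}{\|G\delta_a\|}\le(1+\vartheta)\Big(\sqrt{m_a(w)}+\sqrt{m_a^b(w)}\Big).
\]
The second bound follows, since $\vartheta/(1+\vartheta)\geq\min\{1,\vartheta\}/2$.
\end{proof}

\subsection{The two point estimate}

We now apply the scattering estimate in both directions.

\begin{lemma}[Two point estimate]\label{l:two}
Let $U,V$ be random sets, $P=\PP(o\in U)\PP(o\in V)$ and $\kappa>0$. For $b\in S$ let
\[
\cE_b=\{\kappa_{o,b}>\kappa,\ \ o\in U\cap U^b,\ \ b\in V\cap V^o\}.
\]
Then, uniformly in $z\in\h$,
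\[
\av\PP(\cE_b)\lesssim\xi+\min\big\{P,\ (P\xi^2/\kappa)^{2/3}\big\}.
\]
\end{lemma}
\begin{proof}
We have $\PP(\cE_b)\le P+\Cov(1_{\{o\in U\}},1_{\{b\in V\}})$. By \eqref{e:RD2} and the Cauchy--Schwarz inequality, the average of these covariances over $S$ is $\lesssim\xi$. This is the first bound in the minimum.

For the second bound, let
\[
\alpha(v)=\EE\big(1_{\{o\in U\}}m_o(v)\big),\qquad\beta_b(v)=\EE\big(1_{\{b\in V\}}m_b(v)\big),\qquad\Phi_b=\sum_{v\in X}\alpha(v)\beta_b(v).
\]
By mass transport, $\sum_b\beta_b(v)=\sum_w\beta_o(w)$. Hence, \eqref{e:sum} gives
\begin{equation}\label{e:Phi}
\sum_{b\in X}\Phi_b\lesssim P\le 1 .
\end{equation}
The events
\[
\cU_v=\{o\in U,\ m_o(v)\geq\eps_n\},\qquad\cV_{b,w}=\{b\in V,\ m_b(w)\geq\eps_n\}
\]
satisfy $\PP(\cU_v)\le\alpha(v)/\eps_n$ and $\PP(\cV_{b,w})\le\beta_b(w)/\eps_n$. Define $\gamma_b\geq0$ by $\gamma_b^2=\sum_{v,w}\Cov(1_{\cU_v},1_{\cV_{b,w}})^2$. If $b=go$, then the events $\cV_{b,w}$, $w\in X$, are the translates by $g$ of the events $\cV_{o,w}$, $w\in X$. So \eqref{e:RD2} and \eqref{e:sum} yield
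\begin{equation}\label{e:gamma}
\sum_{b\in B_n}\gamma_b^2\lesssim\sum_{v}\PP(\cU_v)\sum_w\PP(\cV_{o,w})\lesssim1 .
\end{equation}

Fix $b\in S$ and write $\vartheta=\vartheta_{o,b}$ and $\vartheta'=\vartheta_{b,o}$. For $v,w\in I(o,b)$, let $\cE$ be the part of $\cE_b\cap\cU_v\cap\cV_{b,w}$ on which
\[
m_o(w)+m_o^b(w)\geq\eps_n\min\{1,\vartheta^2\}\qquad\text{and}\qquad m_b(v)+m_b^o(v)\geq\eps_n\min\{1,\vartheta'^2\}.
\]
By Lemma~\ref{l:scatter}, these at most $Cn^2$ events cover $\cE_b$. On $\cE$ we have $o\in U\cap U^b$ and $b\in V\cap V^o$. Therefore, \eqref{e:flip} gives
\begin{equation}\label{e:theta}
\EE\big(1_{\cE}\min\{1,\vartheta^2\}\big)\lesssim\alpha(w),\qquad\EE\big(1_{\cE}\min\{1,\vartheta'^2\}\big)\lesssim\beta_b(v).
\end{equation}
Since $\cE\subseteq\cV_{b,w}$, it follows that
\[
\PP(\cE\cap\{\vartheta\geq1\})\lesssim\min\{\alpha(w),\beta_b(w)\}\le\Phi_b^{1/2}.
\]
The same bound holds for $\cE\cap\{\vartheta'\geq1\}$, with $v$ in place of $w$.

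Let $y=\PP(\cE\cap\{\vartheta<1,\ \vartheta'<1\})$. Since $\vartheta\vartheta'>\kappa$ on $\cE$, the Cauchy--Schwarz inequality and \eqref{e:theta} give the first of the two bounds
\[
(\kappa y)^2\lesssim\alpha(w)\beta_b(v),\qquad y\le\PP(\cU_v\cap\cV_{b,w})\le\eps_n^{-2}\alpha(v)\beta_b(w)+\gamma_b .
\]
If $y>2\gamma_b$, we multiply them and get $\kappa^2y^3\lesssim\alpha(v)\beta_b(v)\,\alpha(w)\beta_b(w)\le\Phi_b^2$. Altogether,
\[
\PP(\cE_b)\lesssim\gamma_b+\Phi_b^{1/2}+(\Phi_b/\kappa)^{2/3}.
\]
We average over $S$ and use Jensen's inequality, \eqref{e:Phi} and \eqref{e:gamma}.
\end{proof}

By Fubini's theorem, for almost every $E\in\R$ all boundary values $G(x,y)$ at $E$ exist almost surely and those on the diagonal are non-zero. By \eqref{e:flip} the same is true for the configurations $\omega^b$. By Fatou's lemma, Lemma~\ref{l:two} then also holds at $z=E+i0$.

\subsection{The consequence of singular spectrum}

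The following proposition is the only step which uses the spectral type.

\begin{prop}[Kernel estimate]\label{p:key}
Let $\ph:\R\to[0,1]$ be $1$-Lipschitz, and assume that almost surely $H$ has no absolutely continuous spectrum in $\{\ph>0\}$. Let $D$ be a random set such that $o\in D$ implies $o\in D^b$ for all $b\in S$. Then
\[
\av\EE\big(1_{\{o\in D\}}|\ph(H)(o,b)|\big)\lesssim\xi\,\PP(o\in D)^{1/4}\,\tau(\ph(H))+\xi^{5/4}.
\]
\end{prop}
\begin{proof}
Let $q=\PP(o\in D)$ and $N=\tau(\ph(H))\le1$. The measures $\ph\mu_{x,y}$ are almost surely singular and have total mass $\ph(H)(x,y)$. Let $F_{x,y}(E)$ be the boundary values of their Borel transforms, and
\[
\Theta(u)=\av\int_\R\PP\big(o\in D,\ |F_{o,b}(E)|>u\big)\,dE,\qquad u>0.
\]
We claim that
\begin{equation}\label{e:Theta}\tag{$\heartsuit$}
\Theta(u)\lesssim q^{1/4}N\,\frac{\xi}{u}+\Big(\frac{\xi}{u}\Big)^{4/3}+\min\Big\{\xi,\frac1u\Big\}.
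\end{equation}
Assume this for the moment. By Lemma~\ref{l:tails}, the left hand side in the proposition is at most
\[
\frac{\theta}{\pi}\int_0^\infty\frac{u\,\Theta(u)}{u^2+\theta^2}\,du\lesssim q^{1/4}N\xi+\xi^{4/3}\theta^{-1/3}+\theta\xi\Big(1+\log\frac{1}{\theta\xi}\Big),\qquad\theta\in(0,1].
\]
We choose $\theta=\xi^{1/4}$. Since $\log(1/\xi)\le Cn$, the proposition follows.

It remains to prove \eqref{e:Theta}. By \eqref{e:boole} we have $\Theta(u)\le4/u$. So it suffices to prove \eqref{e:Theta} with $\xi$ in place of the minimum.

We first pass from $F$ to $G$. If $\sum_bx_b^2\le a^2$, then the fraction of $b\in S$ with $|x_b|>u$ is at most
\begin{equation}\label{e:cheb}
\min\{1,(a\xi/u)^2\}\le(a\xi/u)^{4/3}.
\end{equation}
Let $J=[-K-1,K+1]$. For $E\notin J$ we have $\sum_bF_{o,b}(E)^2\le(|E|-K)^{-2}$. So these energies contribute at most $C(\xi/u)^{4/3}$ to $\Theta(u)$. For almost every $E\in J$, dominated convergence gives
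\begin{equation}\label{e:FG}
F_{x,y}(E)=\ph(E)G(x,y)+\psi_E(H)(x,y),\qquad\psi_E(t)=\frac{\ph(t)-\ph(E)}{t-E},\quad\psi_E(E)=0 .
\end{equation}
From here on $G$ is evaluated at $E+i0$. Since $\|\psi_E(H)\|\le1$, the event $|\psi_E(H)(o,b)|>u/2$ contributes at most $C(\xi/u)^{4/3}$, again by \eqref{e:cheb}. We are left with the event
\begin{equation}\label{e:event}
o\in D,\qquad\ph(E)|G(o,b)|>u/2 .
\end{equation}

Next, we sort by the size of the diagonal terms. Let $f_x=\ph(E)|G(x,x)|$. We define random sets by $V_4=X$ and $V_s=\{x : f_x>s/4\}$ for $s=8,16,32,\ldots$, and we put $\Lambda_s(E)=s\,\PP(o\in V_s)$. For $s\geq8$, \eqref{e:FG} shows that $o\in V_s$ implies $|F_{o,o}(E)|>s/8$. Hence, by \eqref{e:boole},
\begin{equation}\label{e:levels}
\Lambda_4=4,\qquad\int_J\Lambda_s(E)\,dE\le16N\quad\text{for }s\geq8 .
\end{equation}
Let $s_*$ be the power of two in $[8/\xi,16/\xi)$. By \eqref{e:levels}, the event $\max\{f_o,f_b\}>s_*$ contributes at most $4\xi$. By Lemma~\ref{l:two} with $U=V=X$, the contribution of the event $\kappa_{o,b}>1/2$ is $\lesssim\xi$.

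Assume now that \eqref{e:event} holds, but neither of these two events. Let $s,s'\in\{4,8,16,\ldots,s_*\}$ be minimal with $f_o\le s$ and $f_b\le s'$. Then
\[
\kappa_{o,b}=\frac{\ph(E)^2|G(o,b)|^2}{f_of_b}>\frac{u^2}{4ss'} .
\]
By \eqref{e:rank} and $\kappa_{o,b}\le1/2$, we have $f_o^b\geq f_o/2$ and $f_b^o\geq f_b/2$. So the event $\cE_b$ of Lemma~\ref{l:two} occurs with $U=D\cap V_s$, $V=V_{s'}$ and $\kappa=u^2/(4ss')$. For these sets $P\le q$ and $Pss'\le\Lambda_s\Lambda_{s'}$. Thus, the pair $(s,s')$ contributes
\[
\lesssim\xi+\int_J\min\Big\{q,\ \big(\Lambda_s\Lambda_{s'}\big)^{2/3}(\xi/u)^{4/3}\Big\}\,dE .
\]
If $s=4$ or $s'=4$, the integral is at most $C(\xi/u)^{4/3}$ by \eqref{e:levels} and H\"older's inequality. If $s,s'\geq8$, we use $\min\{x,y\}\le x^{1/4}y^{3/4}$ and \eqref{e:levels} to bound it by
\[
q^{1/4}\,\frac{\xi}{u}\int_J\sqrt{\Lambda_s\Lambda_{s'}}\,dE\le16\,q^{1/4}N\,\frac{\xi}{u}.
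\]
There are at most $Cn^2$ pairs $(s,s')$, and \eqref{e:Theta} follows.
\end{proof}

\subsection{The rare regions at the spectral edge}

We now construct the set $D$. The argument follows the idea of intermittency from the parabolic Anderson model \cite{GM}. Let
\[
Z(t)=\tau(h_t(H)),\qquad\ell(t)=-\log Z(t)\geq0 .
\]
For finite $Y\subset X$, let $H_Y$ and $A_Y$ be the restrictions of the matrices $H$ and $A$ to $Y$. Since $H$ has non-negative entries,
\begin{equation}\label{e:trace}
\sum_{x\in Y}h_t(H)(x,x)\geq\operatorname{tr}h_t(H_Y)\geq h_t(\|H_Y\|).
\end{equation}

\begin{lemma}\label{l:lifshitz}
For large $t$ we have $\ell(t)\geq c\sqrt t$, and $\ell(t)/t\to0$ as $t\to\infty$.
\end{lemma}
\begin{proof}
With positive probability all edges in $B_r$ are open. So \eqref{e:trace} gives $\limsup\ell(t)/t\le\rho-\|A_{B_r}\|$, which tends to zero as $r\to\infty$.

For the lower bound, the Cauchy--Schwarz inequality gives
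\[
|f(x)|^2\le(\rho+\eta-A)^{-1}(x,x)\,\as{f,(\rho+\eta-A)f},\qquad\eta>0 .
\]
Hence $|f(x)|^2\le\cG(o,o)\as{f,(\rho-A)f}$. Summing over $x\in Y$, we find $\|A_Y\|\le\rho-c/|Y|$.

We expand $Z(t)$ into closed walks at $o$ and let $l\in\N$. A walk which visits more than $l$ vertices is open with probability at most $p^l$, and the total weight of all walks is $g_t(o,o)\le1$. Every other walk lies in one of the at most $K^{2l}$ connected sets of $l$ vertices which contain $o$. Thus
\[
Z(t)\le p^l+K^{2l}e^{-ct/l}.
\]
We take for $l$ the integer part of a small multiple of $\sqrt t$.
\end{proof}

\begin{lemma}[Rare regions]\label{l:rare}
Along a sequence of times $t\to\infty$ there are numbers $L=L(t)$ with $t^{1/3}=o(L)$ and $L=o(t)$, and random sets $D=D(t)$, such that:
\begin{itemize}
\item[(a)] $Z(4t)\le Z(t)^4e^{8L}$.
\item[(b)] $\PP(o\in D)\le e^{-L+o(L)}$ and $\EE\big(1_{\{o\in D\}}h_t(H)(o,o)\big)\geq Z(t)e^{-o(L)}$.
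\item[(c)] The event $\{o\in D\}$ is increasing and depends only on the restriction of $H$ to a ball of radius $o(L)$ around the vertex $o$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\delta(t)=2\ell(t)-\ell(2t)$ and $a_j=2^{-j}\delta(2^j)$. By Lemma~\ref{l:lifshitz} we have $a_j\to0$ and, for large $i$,
\[
\sum_{j\geq i}a_j=2^{1-i}\ell(2^i)\geq c\,2^{-i/2}.
\]
So $a_i\geq2^{-3i/5}$ for infinitely many $i$. For each such $i$, choose $j\geq i$ with $a_j$ maximal, and put
\[
t=2^{j+1},\qquad L=\delta(t/2)=2^ja_j .
\]
Then $2^{2j/5}\le L=o(t)$. Maximality gives $\delta(t)\le2L$ and $\delta(2t)\le4L$. Hence $4\ell(t)-\ell(4t)=2\delta(t)+\delta(2t)\le8L$, which is (a).

Let $r=\lceil t^{1/3}\rceil$ and $W(x)=\|H_{B(x,8r)}\|\in[0,\rho]$. The functions of Lemma~\ref{l:partition} satisfy $1-\sum_i\chi_i(x)\chi_i(y)=\frac12\sum_i(\chi_i(x)-\chi_i(y))^2$. Therefore,
\[
\as{f,Hf}\le\sum_i\as{\chi_if,H\chi_if}+Cr^{-2}\|f\|^2\le\as{f,(W+Cr^{-2})f}.
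\]
So $T=W+Cr^{-2}-H$ is a non-negative equivariant operator. Since $\tau$ is a trace, we have $\frac{d}{ds}\tau(h_t(H+sT))=t\,\tau(T\,h_t(H+sT))\geq0$. This yields
\[
Z(t)\le e^{Ct/r^2}\,\EE\,h_t(W(o)).
\]
Note that $e^{Ct/r^2}$, $|B_{8r}|$ and $t$ are all $e^{o(L)}$. Dividing $[0,\rho]$ into intervals of length $1/t$, we find $E_*$ such that $q_0=\PP(W(o)\geq E_*)$ satisfies
\begin{equation}\label{e:q0}
q_0\,h_t(E_*)\geq Z(t)e^{-o(L)}.
\end{equation}
Let $D$ be the union of the balls $B(x,8r)$ with $W(x)\geq E_*$. Then (c) holds with the ball $B_{16r}$. By \eqref{e:trace} and mass transport,
\[
q_0\,h_s(E_*)\le|B_{8r}|\ \EE\big(1_{\{o\in D\}}h_s(H)(o,o)\big)\le|B_{8r}|\,Z(s),\qquad s>0 .
\]
For $s=t$, the first inequality and \eqref{e:q0} give the second part of (b). For $s=t/2$ we get, again with \eqref{e:q0},
\[
q_0=\frac{(q_0h_{t/2}(E_*))^2}{q_0h_t(E_*)}\le\frac{Z(t/2)^2}{Z(t)}\,e^{o(L)}=e^{-L+o(L)}.
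\]
Since $\PP(o\in D)\le|B_{8r}|\,q_0$, the first part of (b) follows.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Let $\eps=1/200$ and take $t_0,\lambda,n_0$ from Lemma~\ref{l:slow}. These numbers do not depend on $p$. We define $p_0\in(0,1)$ by
\[
t_0\rho\,(p_0^{-2}-1)=\eps\lambda .
\]

\begin{lemma}\label{l:final}
Let $p\in(p_0,1)$ and $E_0<\rho$. With positive probability, $H$ has absolutely continuous spectrum in $(E_0,\infty)$.
\end{lemma}
\begin{proof}
Assume the contrary. Let $t,L,D$ be as in Lemma~\ref{l:rare}, with $t$ large, and put
\[
Z=Z(t),\qquad k=\lceil22L/\lambda\rceil,\qquad n=kn_0,\qquad s=kt_0/p^2 .
\]
As $L=o(t)$, we have $s\le t$. Let $S$ be the set from Lemma~\ref{l:slow} with the ball from Lemma~\ref{l:rare}~(c) removed. This ball has $e^{o(L)}$ elements, so
\begin{equation}\label{e:xi}
\xi=|S|^{-1/2}\le2e^{-(1-\eps)k\lambda}\le e^{-21L}.
\end{equation}
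Moreover, $o\in D$ implies $o\in D^b$ for all $b\in S$. We estimate
\[
M=\av\EE\big(1_{\{o\in D\}}\,h_{t+s}(H)(o,b)\big)
\]
from below and from above.

\emph{Lower bound.} A walk of length $j\geq1$ is open with probability at least $p^{2j}$. So, for $b\in S$,
\[
\EE\,h_s(H)(o,b)\geq e^{s(p^2A-\rho)}(o,b)=e^{-kt_0\rho(p^{-2}-1)}g_{kt_0}(o,b)\geq e^{-(1+\eps)k\lambda}.
\]
We have $h_{t+s}(H)(o,b)\geq h_t(H)(o,o)\,h_s(H)(o,b)$. Both $1_{\{o\in D\}}h_t(H)(o,o)$ and $h_s(H)(o,b)$ are increasing functions of $\omega$, so they are positively correlated by the Harris inequality \cite{LP}. With Lemma~\ref{l:rare}~(b) we obtain
\begin{equation}\label{e:lower}
M\geq Z\,e^{-(1+\eps)k\lambda-o(L)}.
\end{equation}

\emph{Upper bound.} We truncate $h_{t+s}$ on both sides and let
\[
\ph=\min\big\{(h_{t+s}-e^{-L}Z)_+,\ e^{5L}Z\big\}.
\]
If $\ph(E)>0$, then $E>\rho-(L+\ell(t))/t$. For large $t$ this implies $E>E_0$, by Lemma~\ref{l:lifshitz}. Both $\ph$ and its Lipschitz constant are bounded by $4te^{5L}Z$. On $(-\infty,\rho]$ we have $\ph\le h_{t+s}\le h_t$, so $\tau(\ph(H))\le Z$. We apply Proposition~\ref{p:key} to $\ph/(4te^{5L}Z)$. Using Lemma~\ref{l:rare}~(b) and \eqref{e:xi}, we get
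\[
\av\EE\big(1_{\{o\in D\}}|\ph(H)(o,b)|\big)\le Cn^C\xi Z\big(e^{-L/4+o(L)}+4te^{5L}\xi^{1/4}\big)\le\xi Z\,e^{-L/4+o(L)}.
\]
The remainder $\psi=h_{t+s}-\ph$ satisfies $0\le\psi\le e^{-L}Z+h_{2t}/(e^{5L}Z)$ on $(-\infty,\rho]$. By the Cauchy--Schwarz inequality and Lemma~\ref{l:rare}~(a),
\[
\av\EE|\psi(H)(o,b)|\le\xi\,\tau(\psi(H)^2)^{1/2}\le\xi\Big(e^{-L}Z+\frac{Z(4t)^{1/2}}{e^{5L}Z}\Big)\le2\xi Ze^{-L}.
\]
Adding the two bounds and using \eqref{e:xi}, we arrive at
\begin{equation}\label{e:upper}
M\le Z\,e^{-(1-\eps)k\lambda-L/4+o(L)}.
\end{equation}

By \eqref{e:lower} and \eqref{e:upper},
\[
L/4\le2\eps k\lambda+o(L)=0.22\,L+o(L).
\]
This is false for large $t$.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $p\in(p_0,1)$ and $E_0<\rho$. Finite clusters have no absolutely continuous spectrum. So, by Lemma~\ref{l:final}, with positive probability there is an infinite cluster $\cC$ such that $A(\cC)$ has absolutely continuous spectrum in $(E_0,\infty)$. This event is $\Gamma$-invariant, so it has probability one by ergodicity.

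By the theorem of Lyons and Schramm \cite{LS}, the infinite clusters of Bernoulli bond or site percolation on a graph with a transitive unimodular group of automorphisms are indistinguishable: given a measurable invariant property of clusters, almost surely either all infinite clusters have it or none has. Hence, almost surely every infinite cluster has absolutely continuous spectrum in $(E_0,\infty)$. We let $E_0\uparrow\rho$ along a sequence. Since $\sigma_{\mathrm{ac}}(A(\cC))$ is a closed subset of $[-\rho,\rho]$, it contains $\rho$.
\end{proof}

\begin{proof}[Proof of the corollary]
The line graph $X'$ of $X$ satisfies (H). Bond percolation on $X$ is site percolation on $X'$, and the infinite clusters $\cC$ of the former correspond to the infinite clusters $\cC'$ of the latter. We orient all edges of $X$ from the first class of the bipartition to the second. Let $\nabla:\ell^2(\cC)\to\ell^2(\cC')$ be the difference operator along the open edges. Then
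\[
\nabla^*\nabla=\Delta(\cC),\qquad\nabla\nabla^*=2+A(\cC').
\]
These two operators are unitarily equivalent on the orthogonal complements of their kernels. In the same way, $\|\Delta(X)\|=2+\|A(X')\|$. The statement now follows from the theorem applied to $X'$.
\end{proof}

\begin{thebibliography}{CMB}

\bibitem[ASW]{ASW} M. Aizenman, R. Sims, S. Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields \textbf{136} (2006), 363--394.

\bibitem[AW]{AW} M. Aizenman, S. Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. \textbf{15} (2013), 1167--1222.

\bibitem[AB]{AB} A. Arras, C. Bordenave, \emph{Existence of absolutely continuous spectrum for Galton--Watson random trees}, Comm. Math. Phys. \textbf{403} (2023), 495--527.

\bibitem[BO1]{BO1} S. Becker, I. Oltman, \emph{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, preprint (2026), arXiv:2609.20798.

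\bibitem[BO2]{BO2} S. Becker, I. Oltman, \emph{Quantum percolation conjecture on regular trees}, preprint (2026), arXiv:2609.38017.

\bibitem[Bo]{Bo} C. Bordenave, \emph{On quantum percolation in finite regular graphs}, Ann. Henri Poincar\'e \textbf{16} (2015), 2465--2497.

\bibitem[BSV]{BSV} C. Bordenave, A. Sen, B. Vir\'ag, \emph{Mean quantum percolation}, J. Eur. Math. Soc. \textbf{19} (2017), 3679--3707.

\bibitem[BCS]{BCS} E. Bordiga, G. Cipolloni, M. Salvi, \emph{Sharp threshold for the emergence of absolutely continuous spectrum in Galton--Watson trees}, preprint (2026), arXiv:2612.26946.

\bibitem[CMB]{CMB} A. Chen, J. Maciejko, I. Boettcher, \emph{Anderson localization transition in disordered hyperbolic lattices}, arXiv:2310.07978.

\bibitem[CMR]{CMR} J.A. Cima, A.L. Matheson, W.T. Ross, \emph{The Cauchy transform}, Mathematical Surveys and Monographs \textbf{125}, Amer. Math. Soc., 2006.

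\bibitem[D]{D} P.L. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

\bibitem[FHS]{FHS} R. Froese, D. Hasler, W. Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. \textbf{269} (2007), 239--257.

\bibitem[GM]{GM} J. G\"artner, S.A. Molchanov, \emph{Parabolic problems for the Anderson model. I. Intermittency and related topics}, Comm. Math. Phys. \textbf{132} (1990), 613--655.

\bibitem[GH]{GH} \'E. Ghys, P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progress in Mathematics \textbf{83}, Birkh\"auser, 1990.

\bibitem[G]{G} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. \textbf{27} (2014), 893--928; arXiv:1209.3217.

\bibitem[dH]{dH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{307} (1988), 771--774.

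\bibitem[J]{J} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem[Ke]{Ke} M. Keller, \emph{Absolutely continuous spectrum for multi-type Galton Watson trees}, Ann. Henri Poincar\'e \textbf{13} (2012), 1745--1766; arXiv:1109.1959.

\bibitem[Kl]{Kl} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133} (1998), 163--184.

\bibitem[LSZ]{LSZ} S. Liu, Y. Shi, Z. Zhang, \emph{Absolutely continuous spectrum for the Anderson--Bernoulli model at large disorder and quantum percolation in high dimensions}, preprint, as cited in \cite{YY}.

\bibitem[LP]{LP} R. Lyons, Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem[LS]{LS} R. Lyons, O. Schramm, \emph{Indistinguishability of percolation clusters}, Ann. Probab. \textbf{27} (1999), 1809--1836.

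\bibitem[O]{O} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.

\bibitem[R]{R} J. Roe, \emph{Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2489--2490.

\bibitem[S]{S} M. Sapir, \emph{The rapid decay property and centroids in groups}, J. Topol. Anal. \textbf{7} (2015), 513--541.

\bibitem[V]{V} I. Veseli\'c, \emph{Spectral analysis of percolation Hamiltonians}, Math. Ann. \textbf{331} (2005), 841--865.

\bibitem[YY]{YY} F. Yang, J. Yin, \emph{Delocalization and bulk universality for finite-volume Anderson models at weak disorder}, preprint (2026), arXiv:2612.36895.

\end{thebibliography}
\end{document}
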